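\documentclass[a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsfonts}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fe}{\mathfrak{e}}
\begin{document}
\title{{\bf Canonical measures and Bergman kernels of bounded level}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent The dynamical system of Bergman kernels on $H^0(X,mK_X)$ has a unique fixed point, which is a birationally invariant probability measure $\mu_m$. We prove that $\mu_m$ tends to the normalized canonical measure in total variation, {\em uniformly over all varieties of general type of a given dimension}. No bound is imposed on the volume, on the singularities of the canonical model, or on its Cartier index. In arbitrary nonnegative Kodaira dimension the convergence is uniform in every algebraic family. It follows that the canonical measure is continuous in smooth projective families, and that Tsuji's relative canonical measure has no exceptional smooth fibers.
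\end{abstract}
\tableofcontents

\section{Introduction}

Song--Tian (\cite{s-t}) and Tsuji (\cite{t1}) attached a canonical measure $\mu_{can}$ to every smooth projective variety $X$ of nonnegative Kodaira dimension. Tsuji obtained it as a limit of Bergman kernels of pluricanonical systems. Such a construction leaves open how large a multiple of $K_X$ is needed.

The algebraic form of this question has a famous answer. By Hacon--McKernan, Takayama and Tsuji (\cite{h-m,ta,t2}), the birational class of a variety of general type is recovered from $|mK_X|$, with $m$ depending only on the dimension. Here we show that the K\"ahler--Einstein volume form is recovered in the same uniform way, to any prescribed accuracy.

Let $\mu_m$ be the unique measure of the form
\begin{equation}\label{bal}
\mu_m=\Bigl(\frac1{P_m}\sum_{j=1}^{P_m}|s_j|^2\Bigr)^{1/m}
\quad\mbox{with}\quad
\int_X \frac{s_j\bar s_k}{\mu_m^{m-1}}=\delta_{jk},
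\end{equation}
where $\{s_j\}$ is a basis of $H^0(X,mK_X)$ (see Section \ref{dyn}). Let $V$ be the mass of $\mu_{can}$, and let $\|\cdot\|$ denote total variation.

\begin{theorem}\label{main}
For every $n$ and every $\varepsilon>0$ there is an integer $m(n,\varepsilon)$ such that
\[
\|\mu_m-V^{-1}\mu_{can}\|\leq\varepsilon
\]
for every smooth projective $n$-fold of general type and every $m\geq m(n,\varepsilon)$. \fbox{}
\end{theorem}

Theorem \ref{general} below treats all Kodaira dimensions, and Theorem \ref{relative} gives the consequences for families.

The equation (\ref{bal}) defines Donaldson's canonically balanced metrics (\cite{do}). Their convergence on a fixed canonically polarized manifold is proved in \cite{bbgz,be1}. Other approximations of $\mu_{can}$ on a fixed variety are given in \cite{t1,be2}. These arguments depend on the geometry of the given variety. Already for curves of genus two, that geometry collapses near the boundary of the moduli space. The collapse was analyzed in \cite{c-t} for real dimension four, and in \cite{so} for one-parameter degenerations of canonically polarized manifolds, by semistable reduction. The varieties in Theorem \ref{main} do not lie in a bounded family. Moreover their K\"ahler--Einstein metrics are singular, and we have no bound for their second Chern numbers in terms of the volume.

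The proof has four steps.
\begin{enumerate}
\item[(1)] We remove a pluricanonical divisor of bounded level from the canonical model. The complement $U$ is smooth and parallelizable. Its complete K\"ahler--Einstein volume form dominates $\mu_{can}$ and has mass $O(V)$.
\item[(2)] An obstacle problem for the Hermitian--Yang--Mills equation on the trivial bundle $T_U$ bounds the curvature of $U$ away from a set of small relative volume. This takes the place of Chern numbers.
\item[(3)] A Bochner argument then shows that $O(V)$ charts of definite size cover most of $U$.
\item[(4)] With these charts we construct an approximate solution of (\ref{bal}), and we compare it with $\mu_m$.
\end{enumerate}
Step (2) is a nonlinear version of partial balayage, which was used for Riesz transforms in \cite{oss}. The idea of Step (3) is known for bounded curvature (\cite{ro,c-t}). Step (4) uses Berndtsson's comparison principle (\cite{b}), together with a scaling and counting argument of the kind found in \cite{b-b}.

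The proof uses compactness and gives no explicit value of $m(n,\varepsilon)$. It concerns the system at a fixed level $m$. We make no uniform claim for the system of \cite{t1}, where the level increases and an initial metric must be chosen.
\vspace{3mm}

\noindent{\bf Notations}
\begin{itemize}
\item $P_m=\dim H^0(X,mK_X)$, and $n$ is the Kodaira dimension of $X$. If $n=0$ then $\mu_m=V^{-1}\mu_{can}$, so we assume $n\geq1$.
\item On a Riemannian manifold, $N_rS$ is the open $r$-neighbourhood of a set $S$, and $v(x)$ is the volume of the unit ball centered at $x$. Euclidean balls are written $\BB_r$.
\item On $\mathbb{C}^n$ we put $\omega_0=\ddb|z|^2$ and $dz=\omega_0^n/n!$.
\item The positive constants $c,C$ depend only on $n$ and on the integer $\ell$ of Definition \ref{adm}. A term $O(1)$ in an inequality between weights may depend on $X$.
\end{itemize}

\subsection{Canonical measures}

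Let $f:X\dashrightarrow Y=\operatorname{Proj}R(X,K_X)$ be the map to the canonical model (\cite{bchm}). Take $0\neq\sigma\in H^0(X,\ell K_X)$. It defines an ample effective $\mathbb{Q}$-divisor $\ell P$ on $Y$. We set
\[
D=\operatorname{Supp}P,\qquad U=Y\setminus D,\qquad \tau=f_*|\sigma|^{2/\ell}.
\]
The variety $U$ is affine. For a function $u$ on $U$ we identify the measure $e^{u\circ f}|\sigma|^{2/\ell}$ with $e^u\tau$. This preserves total variation. Then $\mu_{can}$ becomes $\mu=e^\phi\tau$, where $\phi$ is plurisubharmonic and
\begin{equation}\label{ma}
(\ddb\phi)^n=n!\,e^\phi\tau,\qquad V=(2\pi)^nP^n/n!.
\end{equation}
We use two known facts (\cite{egz,s-t,t1}). First, $e^{-\ell\phi}$ is the squared norm of $\sigma$ for a bounded metric on $\ell P$. In particular $\phi$ is locally bounded on $U$ and tends to $+\infty$ along $D$. Second, the density of $\mu$ is bounded below by a positive constant near a general point of each component of $D$, because the Hodge metric has semipositive curvature.

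\subsection{The dynamical system of level $m$}\label{dyn}

For an inner product $G$ on $H^0(X,mK_X)\neq0$, let $K_G=\sum|s_j|^2$, where $\{s_j\}$ is $G$-orthonormal. Define a new inner product by
\[
T(G)(s,s)=\int_X|s|^2\,(K_G/P_m)^{-(m-1)/m}.
\]
The map $T$ is order preserving and homogeneous of degree $1-1/m$. Hence, as in \cite{be1}, it contracts the complete metric $\inf\{a:e^{-a}G\leq G'\leq e^aG\}$ by the factor $1-1/m$. Every orbit converges to the unique fixed point, which is (\ref{bal}). Taking the trace in (\ref{bal}) shows that $\mu_m$ has mass one.

\subsection{The theorem in arbitrary Kodaira dimension}

\begin{definition}\label{adm}
$X$ is {\bf $\ell$-admissible} if there are $\sigma,s_0,\dots,s_n\in H^0(X,\ell K_X)$ with the following properties.
\begin{enumerate}
\item[(1)] $U$ is smooth, and the functions $f_j=s_j/s_0$ define an \'etale morphism $U\to(\mathbb{C}\setminus\{0,1\})^n$.
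\item[(2)] Every nonzero coefficient of $\ell P$ is at least $1$.
\item[(3)] $\tau$ is smooth and positive on $U$. The form $\eta:=\Ric\tau$ is the curvature of the top Hodge bundle, of rank one, of a polarized complex variation of Hodge structure on $U$ whose rank and weight are at most $\ell$. \fbox{}
\end{enumerate}
\end{definition}
The morphism in (1) need not be proper. From now on $m$ is a multiple of $\ell$, unless $X$ is of general type, in which case $m$ is arbitrary.

\begin{theorem}\label{general}
For all $n,\ell$ and $\varepsilon>0$ there is $m(n,\ell,\varepsilon)$ such that $\|\mu_m-V^{-1}\mu_{can}\|\leq\varepsilon$ for every $\ell$-admissible $X$ of Kodaira dimension $n$ and every $m\geq m(n,\ell,\varepsilon)$. \fbox{}
\end{theorem}

Theorem \ref{main} follows from this and Lemma \ref{gt}. We do not know whether $\ell$ can be bounded in terms of $\dim X$ in intermediate Kodaira dimension.

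\section{Domination by a complete K\"ahler--Einstein metric}

\begin{lemma}\label{gt}
There is $\ell=\ell(n)$ such that every $n$-fold of general type is $\ell$-admissible. \fbox{}
\end{lemma}
{\em Proof}. By \cite{h-m,ta,t2}, $|\ell_0K_X|$ is birational for some $\ell_0=\ell_0(n)$. Choose sections $s_0,\dots,s_n$ of $\ell_0K_X$ for which the $f_j$ are algebraically independent. The Wronskian $W=s_0^{n+1}df_1\wedge\dots\wedge df_n$ is a holomorphic pluricanonical form. Put
\[
\sigma=Ws_0\prod_{j=1}^ns_j(s_j-s_0),\qquad \ell=(3n+2)\ell_0+1.
\]
Then $(f_j)$ maps $U$ to $(\mathbb{C}\setminus\{0,1\})^n$ and is \'etale on the smooth locus of $U$. By normality the vector fields $\partial/\partial f_j$ are derivations of $\mathcal{O}(U)$. Derivations preserve the ideal of each component of the singular locus (\cite{se}). On such a component the $df_j$ would be independent, which its dimension forbids. Hence $U$ is smooth. Multiplying all $s_j$ by $\sigma/s_0$ gives (1). Condition (2) holds because $\ell P$ is an integral divisor, and (3) holds with $\eta=0$. \fbox{}
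\vspace{2mm}

We shall use the standard gradient estimate on a complete manifold with $\Ric=-g$:
\begin{equation}\label{grad}
u\geq0,\quad|\Delta u|\leq a\quad\Longrightarrow\quad|\nabla u|\leq C(u+a).
\end{equation}
(Write $u=e^{\Delta}u-\int_0^1e^{t\Delta}\Delta u\,dt$. Then use the Li--Yau estimate and $|\nabla e^{t\Delta}w|\leq Ct^{-1/2}\sup|w|$.)

\begin{proposition}\label{dom}
Let $X$ be $\ell$-admissible. Then $U$ has a complete K\"ahler form $\omega$ with $\Ric\omega=-\omega$. Writing $\nu=\omega^n/n!=e^\rho\tau$, we have:
\begin{enumerate}
\item[(1)] $\sum f_j^*\omega_{FS}\leq C\omega$ and $\omega\leq\ddb\rho\leq C\omega$;
\item[(2)] $\phi\leq\rho+C$ on $U$, and $\rho\leq(1+\ell)\phi+O(1)$ near the general points of $D$;
\item[(3)] $\nu(U)\leq CV$;
\item[(4)] there are compactly supported functions $0\leq\chi_R\uparrow1$ with $\sup|\ddb\chi_R|_\omega\to0$. \fbox{}
\end{enumerate}
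\end{proposition}
{\em Proof}. We use an exhaustion, as in \cite{m-y}. Let $U_j\Subset U$ be strictly pseudoconvex and increase to $U$. Let $\omega_{hyp}$ be the pullback of the product of the Poincar\'e metrics. It has negative Ricci curvature, so $U_j$ has a complete K\"ahler--Einstein form $\omega_j$, whose volume form $e^{\rho_j}\tau$ blows up at $\partial U_j$ (\cite{c-y}).

The Hodge form $\omega_H$ of the variation is closed and semipositive, has holomorphic sectional curvature at most $-c$, and satisfies $0\leq\eta\leq C\omega_H$ (\cite{g}). Thus $\omega_{hyp}+\omega_H$ is K\"ahler with holomorphic sectional curvature at most $-c$. Royden's Schwarz lemma (\cite{r}) gives $\omega_{hyp}+\omega_H\leq C\omega_j$. The Schwarz lemma for volume forms (\cite{y}) bounds $\omega_j^n$ locally from above. Hence the $\omega_j$ are locally uniformly equivalent, and by elliptic regularity a subsequence converges smoothly to a K\"ahler--Einstein form $\omega$. Since $\ddb\rho_j=\omega_j+\eta$, we get (1).

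We have $(\ddb\rho_j)^n\leq Ce^{\rho_j}\tau$. By (\ref{ma}) and the Bedford--Taylor comparison principle, $\phi\leq\rho_j+C$. In particular $\rho_j+a\geq1$ for some $a=a(X)$. By (\ref{grad}), $|\nabla\log(\rho_j+a)|\leq C$. So $\log(\rho+a)$ is a proper function with bounded gradient and bounded complex Hessian. This proves completeness and (4).

Near a general point of $D$, write $D=\{z_1=0\}$. The Schwarz lemma on a punctured polydisk gives $\nu/\mu=O(|z_1|^{-2})$. By Definition \ref{adm}(2), this is $O(e^{\ell\phi})$, which completes (2). As $Y$ is normal, $\rho$ therefore extends to a plurisubharmonic weight on $(1+\ell)P$. By \cite{bo}, $\int_U(\ddb\rho)^n\leq n!(1+\ell)^nV$, and (3) follows. \fbox{}
\vspace{2mm}

For a section $s$ of $mP$ over $U$, we now write $|s|^2$ for the function $|s|^2/|\sigma|^{2m/\ell}$. If $\psi$ is locally bounded on $U$, let $\mathcal{H}_m(\psi)$ be the Hilbert space of all such holomorphic sections with
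\begin{equation}\label{norm}
\int_U|s|^2e^{-(m-1)\psi}\tau<\infty .
\end{equation}
Let $K_m(\psi)=\sum|s_j|^2$ be its Bergman kernel.

\begin{lemma}\label{count}
\begin{enumerate}
\item[(1)] $P_m\leq(2\pi)^{-n}(m+n\ell)^nV$.
\item[(2)] Suppose that $a\geq0$ and $\psi\leq(1+a)\phi+O(1)$ near the general points of $D$. If $m'\geq(1+a)m+\ell$ and $m'\equiv m$ mod $\ell$, then $\dim\mathcal{H}_m(\psi)\leq P_{m'}$ and $\log K_m(\psi)\leq m'\phi+O(1)$. \fbox{}
\end{enumerate}
\end{lemma}
{\em Proof}. (1) Use the lexicographic valuation in the coordinates $f_j-f_j(y)$ at a general point $y$. The Okounkov body $\Sigma$ of $P$ has volume $P^n/n!$, and the sections of level $m$ have exactly $P_m$ distinct values (\cite{l-m}). The body $\ell\Sigma$ contains the standard simplex, so $n\ell\Sigma$ contains the unit cube. Thus $(m+n\ell)\Sigma$ contains $P_m$ unit cubes with disjoint interiors.

(2) If $s$ satisfies (\ref{norm}), then $|s|^2e^{-(1+a)m\phi}$ is Lebesgue integrable near the general points of $D$. Since $e^{-\ell\phi}=O(|z_1|^2)$, the function $|s|^2e^{-m'\phi}$ is bounded there. By normality, $s\sigma^{(m'-m)/\ell}\in H^0(X,m'K_X)$. \fbox{}

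\section{The curvature estimate by an obstacle problem}

\begin{proposition}\label{curv}
For every $Q\geq C$ there is an open set $\Omega\subset U$ with
\[
\nu(N_6\Omega)\leq\frac{C}{Q}\,\nu(U),\qquad
\int_{U\setminus\overline\Omega}|\Rm|^2\,\nu\leq CQ\,\nu(U). \quad\fbox{}
\]
\end{proposition}
{\em Proof}. Let $g$ be the hermitian metric of $\omega$ and let $g_0$ be that of $\sum f_j^*\omega_{FS}$. For a hermitian metric $h$ on $T_U$, put $\KK(h)=\sqrt{-1}\Lambda_\omega\Theta_h$. Let $\Delta=\Lambda_\omega\ddb$. Then $\KK(g)=-I$. By Proposition \ref{dom}(1), we have $g_0\leq Cg$ and $|\Theta_{g_0}|\leq C$, and clearly $\KK(g_0)\geq0$.

We shall find metrics which are globally equivalent to $g_0$, have mean curvature at most $Q$, and converge to $g$ on most of $U$.
\vspace{1mm}

\noindent{\em Step 1. The scalar problem.} For $0<\epsilon<1$ put $g_\epsilon=(g^{-1}+\epsilon g_0^{-1})^{-1}$. This metric is equivalent to $g_0$, so $b=\log(\det g_0/\det g_\epsilon)$ is bounded. It is a quotient of $g\oplus\epsilon^{-1}g_0$, so $\KK(g_\epsilon)\geq-I$. Also $\tr\KK(g_\epsilon)=\tr\KK(g_0)+\Delta b$. Hence, for a constant $A=A(n,\ell)$,
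\[
|\KK(g_\epsilon)|\leq k_\epsilon:=A+\Delta b .
\]
As $\epsilon\to0$, $k_\epsilon$ converges locally smoothly to a function with values in $[0,A]$.

Let $Q\geq4A$ and consider
\begin{equation}\label{obst}
\Delta w=\frac{Qw}{w+\epsilon}-k_\epsilon .
\end{equation}
The function $0$ is a subsolution and $1+\sup b-b$ is a supersolution. So there is a smooth bounded solution $w\geq0$. Both $w+b$ and its Laplacian are bounded. Integrating $\Delta(w+b)$ against $\chi_R$, we get
\begin{equation}\label{mass}
\int_U\frac{Qw}{w+\epsilon}\,\nu=A\,\nu(U).
\end{equation}

\noindent{\em Step 2. The bundle problem.} Put $a=Q/(w+\epsilon)$. We solve
\begin{equation}\label{hym}
\KK(h)+as=0,\qquad h=g_\epsilon e^s .
\end{equation}
This is the perturbed Hermitian--Einstein equation $\sqrt{-1}\Lambda_{a\omega}\Theta_h+s=0$ for the hermitian form $a\omega$. On every smoothly bounded relatively compact domain it has a solution with $s=0$ on the boundary (\cite[Proposition 3.4, Theorem 5.1]{zzz}; see \cite[Proposition 3.4]{w-z} for arbitrary hermitian forms). The standard inequality for the logarithm of a quotient of metrics gives
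\[
\Delta|s|\geq\langle\KK(g_\epsilon)-\KK(h),s/|s|\rangle\geq a|s|-k_\epsilon .
\]
Since $\Delta w=aw-k_\epsilon$, the maximum principle yields $|s|\leq w$.

Local bounds for $h$, $h^{-1}$ and $\KK(h)$ give interior $W^{2,p}$ bounds (\cite[Proposition 1]{b-s}). By exhaustion, we obtain a solution of (\ref{hym}) on $U$ with $|s|\leq w$. It is equivalent to $g_0$, and by (\ref{mass})
\[
|\KK(h)|\leq\frac{Qw}{w+\epsilon},\qquad\int_U|\KK(h)|^2\nu\leq AQ\,\nu(U).
\]

\noindent{\em Step 3. The Chern--Weil identity.} We claim that
\begin{equation}\label{l2}
\int_U|\Theta_h|^2\nu\leq CQ\,\nu(U).
\end{equation}
We may assume $n\geq2$, and we argue as in \cite{sim}. Write $h=g_0e^u$, with $u$ bounded. Then $\Delta\tr e^u\geq c_\epsilon|\bar\partial u|^2-C_\epsilon$. Integration against $\chi_R$ shows that $\bar\partial u\in L^2$.

The difference $\tr\Theta_h^2-\tr\Theta_{g_0}^2$ is a constant multiple of $\partial\bar\partial\int_0^1\tr(u\,\Theta_{g_0e^{tu}})dt$. Up to a $\bar\partial$-exact form, the last integral is bounded by $C_\epsilon(|\Theta_{g_0}|+|\bar\partial u|^2)$, which is integrable. Pair with $\chi_R\omega^{n-2}$ and let $R\to\infty$. By Proposition \ref{dom}(4),
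\[
\int_U(|\Theta_h|^2-|\KK(h)|^2)\nu=\int_U(|\Theta_{g_0}|^2-|\KK(g_0)|^2)\nu .
\]
This proves (\ref{l2}).
\vspace{1mm}

\noindent{\em Step 4. The limit $\epsilon\to0$.} By (\ref{mass}), $\nu\{w\geq\epsilon\}\leq2A\nu(U)/Q\leq\nu(U)/2$. So $w\leq\epsilon$ somewhere in a fixed compact set. By (\ref{obst}) and the Harnack inequality, a subsequence converges in $C^1_{loc}$ to a function $w_0\geq0$. For $\Omega=\{w_0>0\}$ we have
\[
\nu(\Omega)\leq2A\nu(U)/Q,\qquad|\Delta w_0|\leq Q,\qquad\Delta w_0\geq Q/2\ \mbox{ on }\Omega .
\]
Outside $\overline\Omega$, the metrics $h$ converge to $g$ locally uniformly and weakly in $W^{2,p}_{loc}$. So (\ref{l2}) gives the curvature bound.

Let $x\in\Omega$. By Laplacian comparison, $w_0-cQ\,d(x,\cdot)^2$ is subharmonic on $\Omega\cap B(x,1)$. It is positive at $x$ and nonpositive on $\partial\Omega$. Hence $w_0(y)\geq cQ$ for some $y$ with $d(x,y)=1$. By (\ref{grad}), $\Omega$ contains a ball of radius $c$ about $y$. By the Bishop--Gromov inequality, $\Omega$ thus occupies a definite fraction of $B(z,8)$ for every $z\in N_6\Omega$. A covering argument gives $\nu(N_6\Omega)\leq C\nu(\Omega)$. \fbox{}

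\section{Construction of the charts}

The bound of Proposition \ref{curv} deteriorates as the exceptional set shrinks. We therefore need a Bochner inequality with a boundary term. Until Section \ref{chartsec}, constants depend only on $d$.

\begin{proposition}\label{boch}
Let $M_i$ be complete $d$-dimensional manifolds with $\Ric=-g$ and finite volume, and let $\PP$ denote the normalized volume. Let $S_i\subset M_i$ be Borel sets with
\[
\sup_{S_i}v\to0,\qquad\int_{N_5S_i}(1+|\Rm|^2)\,d\PP\leq\Lambda,\qquad\PP(N_1S_i\setminus S_i)\leq\alpha .
\]
Then $\limsup\PP(S_i)\leq C(\kappa^2\Lambda+\alpha/\kappa)$ for every $\kappa\in(0,1)$. \fbox{}
\end{proposition}

We shall show that, at most points, the shortest loops span an abelian algebra of $1$-jets of Killing fields, and that this algebra is parallel in the limit.

\subsection{Flows on the frame bundle}

Put $F=(1+|\Rm|^2)^{1/2}$. The equation $\Delta\Rm=\Rm*\Rm$ and the refined Kato inequality (\cite{cgh}) give $\Delta F\geq c|\nabla\Rm|^2/F-CF^2$. Testing with the square of a Lipschitz cutoff and using the Cauchy--Schwarz inequality, we get
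\begin{equation}\label{w11}
\int_{N_4S_i}(F^2+|\nabla\Rm|)\,d\PP\leq C\Lambda .
\end{equation}

The orthonormal frame bundle is parallelized by the standard vector fields $X_A$, where $A\in\fe=\mathbb{R}^d\oplus\mathfrak{so}(d)$. Their time-one flows $\Phi^A$ preserve the natural volume, whose normalization we again call $\PP$. At a frame $p$ we have $[X_A,X_{A'}]=X_{c_p(A,A')}$, with
\begin{equation}\label{br}
c_p((w,B),(w',B'))=(Bw'-B'w,\ [B,B']-\Rm_p(w,w')).
\end{equation}
Let $q(p,A)$ and $E(p,A)$ be the averages of $F$ and of $F^2+|\nabla\Rm|$ along the path $\Phi^{tA}p$, $0\leq t\leq1$. Then $q^2\leq E$. By (\ref{w11}), for each $|A|\leq1$ the integral of $E(\cdot,A)$ over the frames above $N_3S_i$ is at most $C\Lambda$.

Let $\Pi(p,A)$ and $J(p,A)$ in $\operatorname{End}\fe$ be the derivatives of $\Phi^Ap$ in $p$ and in $A$. The first is the solution operator of $\dot\xi=c(\xi,A)$ along the path. The second is the average over $t$ of the solution operators from time $t$ to time $1$. Hence, if $|A|q\leq1$ and $|\xi|\leq1$,
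\begin{equation}\label{exp}
\begin{gathered}
\Pi\xi=\xi+c_p(\xi,A)+O(|A|^2E),\qquad J\xi=\xi+\tfrac12c_p(\xi,A)+O(|A|^2E),\\
\Pi,\,J=I+O(|A|q),\qquad|dq|\leq CE .
\end{gathered}
\end{equation}

For a dyadic number $s\leq1$, set
\[
e_{p,s}(A)=\Phi^{sA}p,\qquad\mathcal{G}_{p,s}=\{A:q(p,sA)\leq s^{-3/4}\},\qquad
\vartheta(p,s)=\frac{\operatorname{vol}e_{p,s}(\mathcal{G}_{p,s}\cap\BB_1)}{\operatorname{vol}\BB_s}.
\]
Here volumes are not normalized. Two points with the same image under $e_{p,s}$ are called {\em partners}.

Since $\vartheta(p,s)\to1$ as $s\to0$, there is a largest dyadic $\lambda=\lambda(p)$ such that $\vartheta(p,s)\geq3/4$ for all dyadic $s\leq\lambda$. By Bishop--Gromov, $v\to0$ uniformly on $N_3S_i$, so $\lambda\to0$ uniformly there. Put
\[
Z(p,A)=\{A'-A:\ A'\in\mathcal{G}_{p,\lambda},\ e_{p,\lambda}(A')=e_{p,\lambda}(A)\}.
\]
A frame $p$ above $N_3S_i$ is {\em $L$-good} if $F(p)\leq L$ and $\int_{\BB_1}E(p,sA)\,dA\leq s^{-1/10}$ for all dyadic $s\leq1/L$. The remaining frames above $N_3S_i$ have measure at most $C\Lambda L^{-1/10}$. A sequence of subsets of a fixed ball in $\fe$ is {\em negligible} if its measure tends to $0$.

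\subsection{The shortest periods commute}

The next lemma is a measure-theoretic form of the Zassenhaus--Margulis argument. For functions of bounded variation we refer to \cite{afp}.

\begin{lemma}\label{lattice}
Let $p_i$ be $L$-good, with $c_{p_i}\to c_\infty$. Along a subsequence, the closed sets $Z(p_i,A)$ converge, locally in measure with respect to $A$, to a discrete subgroup $\Gamma\neq0$ of $\fe$ which is independent of $A$. We have $c_\infty(\Gamma,\Gamma)=0$. Moreover, within any bounded part of $\mathcal{G}_{p_i,\lambda}$, the partners of a negligible set form a negligible set. \fbox{}
\end{lemma}
{\em Proof}. Put $s=\lambda(p_i)$ and $e=e_{p_i,s}$. Write $q(A),E(A),J(A)$ for the values at $(p_i,sA)$, and fix a large $R$. Then $\int_{\BB_R}E=O(s^{-1/10})$.

By (\ref{exp}) and the coarea formula, there is a regular value $u\in[s^{-3/4},2s^{-3/4}]$ of $q$ such that $G=\overline{\BB}_R\cap\{q\leq u\}$ has boundary area $O(s^{33/20})$ inside $\BB_R$. Also $\BB_R\setminus G$ has measure $O(s^{7/5})$. Near the compact set $G$, the map $e$ is a local diffeomorphism. Each local branch $A\mapsto A'$ of the partner relation in $G$ has derivative
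\[
J(A')^{-1}J(A)=I+O\bigl(s(q(A)+q(A'))\bigr)=I+o(1).
\]

\noindent{\em Step 1. Most fibers are separated.} For $A\in G$, let $\delta(A)$ be the distance from $A$ to its nearest other partner in $G$, truncated at $1$. Put $\delta=0$ outside $G$. In a finite subset of Euclidean space, a given point is a nearest neighbour of at most $C$ other points. We use this to change variables from $A$ to its nearest partner.

The function $\delta$ jumps only where $A$ or a nearest partner lies on $\partial G$. So its jump set in $\BB_{R-2}$ has area $o(s)$. Its absolutely continuous gradient has $L^2$ norm at most $Cs\|q\|_{L^2}=O(s^{19/20})$. By the Poincar\'e inequality, $\delta$ is within $O(s^{19/20})$ of a constant in $L^1$. Let $\delta_0$ be a limit of these constants. If $\delta_0=0$, then $e$ is at least two-to-one on almost all of $\BB_1$, so $\vartheta(p_i,s)\leq1/2+o(1)$. Hence $\delta_0>0$.

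The set $\{\delta\leq\delta_0/2\}$ has measure $O(s^{19/20})$. By the Cauchy--Schwarz inequality, the integral of the absolutely continuous gradient over this set is $o(s)$. The coarea formula then gives $\delta_1\in(\delta_0/4,\delta_0/2)$ such that $G'=\{\delta>\delta_1\}$ has perimeter $o(s)$ in $\BB_{R-2}$. Its complement is negligible, and the fibers of $e|_{G'}$ are $\delta_1$-separated. In particular $e|_{G'}$ has bounded multiplicity. This proves the last assertion of the lemma.
\vspace{1mm}

\noindent{\em Step 2. An almost constant quantity.} For partners $A,A'$ put
\[
\pi(A,A')=A'-A+\tfrac s2\,c_{p_i}(A,A').
\]
Move both points by $\dot A=J(A)^{-1}\xi$ and $\dot A'=J(A')^{-1}\xi$. By (\ref{exp}), the terms of order $s$ in $\dot\pi$ cancel. So along each branch
\[
|d\pi|\leq C_{R,L}\,s^2(E(A)+E(A')).
\]
For $\chi\in C^1_c(\BB_{R/4})$ and $A\in G'$, let $n_\chi(A)=\sum\chi(\pi(A,A'))$, summed over the partners $A'\in G'$. Extend $n_\chi$ by zero. Since the multiplicity is bounded, its total variation in $\BB_{R/2}$ is $O(s^{19/10})+o(s)$. Therefore
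\begin{equation}\label{const}
n_\chi\mbox{ is within $o(s)$ of a constant in }L^1(\BB_{R/2}).
\end{equation}
Apply this to a countable dense set of $\chi$, and take a diagonal subsequence in $R$. It follows that $Z(p_i,A)$ converges in measure to a discrete set $\Gamma$ independent of $A$. Since $\vartheta(p_i,2s)<3/4$, we have $\Gamma\neq\{0\}$.
\vspace{1mm}

\noindent{\em Step 3. The group law.} Let $\gamma\in\Gamma$. Outside a negligible set, $A$ has a unique partner $T_\gamma A\in G'$ near $A+\gamma$. Apply (\ref{const}) with $\chi$ equal to a coordinate function near $\gamma$ and to zero near the other points of $\Gamma$. We obtain vectors $\gamma_i\to\gamma$, independent of $A$, with $\pi(A,T_\gamma A)=\gamma_i+o(s)$ outside a negligible set.

Take $A'=T_\gamma A$ and $A''=T_{\gamma'}A'$. Being partners is an equivalence relation, so $-\gamma$ and $\gamma+\gamma'$ belong to $\Gamma$. The identity
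\[
\pi(A,A'')=\pi(A,A')+\pi(A',A'')-\tfrac s2\,c_{p_i}(A'-A,A''-A')
\]
gives $(\gamma+\gamma')_i=\gamma_i+\gamma'_i-\frac s2c_\infty(\gamma,\gamma')+o(s)$. Interchanging $\gamma$ and $\gamma'$, we find $c_\infty(\gamma,\gamma')=0$. \fbox{}

\subsection{Transport of the periods}

We write $\fg$ for the real span of $\Gamma$.

\begin{lemma}\label{transport}
Fix a unit vector $\xi\in\fe$ and $r\in(0,1)$, and put $p'=\Phi^{r\xi}p$. After discarding frames above $N_2S_i$ of arbitrarily small measure, uniformly in $i$, the following holds. The frames $p,p'$ are $L$-good for a fixed $L$, and $\Pi(p,r\xi)^{\pm1}$ is bounded. If $p_i,p_i'$ have limits $\Gamma,\Gamma'$ as in Lemma \ref{lattice} and $\Pi(p_i,r\xi)\to\Pi$, then $\fg'=\Pi\fg$. \fbox{}
\end{lemma}
{\em Proof}. We first discard the frames with $q(p,r\xi)>L$. For a small dyadic $s$ and an initial value $|A|<s$, consider the system
\[
\dot p=X_\xi,\qquad\dot A=J(p,A)^{-1}(\xi-\Pi(p,A)\xi)=c_p(A,\xi)+O(|A|^2E).
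\]
We stop it when $t=r$, $q(p,A)=s^{-3/4}$ or $|A|=2e^{CL}s$. By construction, $\Phi^Ap$ also moves by $X_\xi$. So the system preserves the measure $\det J\,d\PP\,dA$, and $\det J=1+O(s^{1/4})$.

Consequently the quantity $E|_{t=0}+\int E\,dt$ has mean at most $C_L\Lambda$ over the initial values. Where it is at most $s^{-1/2}$, (\ref{exp}) gives $q=O(s^{-1/2})$ throughout. By Gronwall's lemma the solution then reaches $t=r$, with
\[
A(r)=\Pi(p,r\xi)A+O(s^{3/2}).
\]
Outside a set of $p$ of measure $O(s^{1/4})$, this holds for all but a fraction $s^{1/4}$ of the $A\in\BB_s$. We discard these exceptional $p$ for all dyadic $s\leq s_0$. Their total measure is $O(s_0^{1/4})$.

For the remaining $p_i$ and any scales $s_i\to0$, the rescaled map $A\mapsto A(r)$ is defined off a negligible set. It is injective, has Jacobian $1+o(1)$, and converges to $\Pi$. Its inverse therefore has the same properties, with $\Pi^{-1}$. Both maps respect the sets $\mathcal{G}$ and the partner relation.

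Put $\lambda=\lambda(p_i)$ and $\lambda'=\lambda(p_i')$, and take $0\neq\gamma\in\Gamma$. By the last assertion of Lemma \ref{lattice}, at $p_i'$ and at scale $\lambda$, almost every point $A$ has a partner near $A+\Pi\gamma$. So $\vartheta(p_i',R\lambda)<3/4$ for a fixed large dyadic $R$, and hence $\lambda'<R\lambda$. By symmetry, $\lambda/\lambda'$ has a limit $k\in(0,\infty)$ along a subsequence. Transporting partners in both directions gives $\Gamma'=k\Pi\Gamma$. \fbox{}

\subsection{The Bochner inequality}

Give $\fe$ the norm $|w|^2+\kappa^2|B|^2$. Let $e_1,\dots,e_d$ be the standard basis of $\mathbb{R}^d$. For a subspace $\fg$ with orthonormal basis $(w_j,B_j)$, put
\[
H_a(\fg)=\sum_j\langle B_je_a,w_j\rangle .
\]
This is a smooth function on each Grassmannian, and $|H_a|\leq C/\kappa$. Given a curvature tensor, define $c$ by (\ref{br}). Let $\mathcal{D}(\fg)$ be the sum over $a$ of the derivative of $H_a$ along the linear vector field $A\mapsto c(A,e_a)$. This field is $\dot w=Be_a$, $\dot B=\Rm(e_a,w)$.

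\begin{lemma}\label{div}
If $\Ric=-g$, $\fg\neq0$ and $c(\fg,\fg)=0$, then $\mathcal{D}(\fg)\geq1-C\kappa^2F^2$. \fbox{}
\end{lemma}
{\em Proof}. Choose the basis so that the $w_j$ are orthogonal. Put $\beta_j=\kappa|B_j|$ and $\beta=\max\beta_j$, so that $|w_j|^2=1-\beta_j^2$. By hypothesis $B_jw_k=B_kw_j$. Differentiating $H_a$, with the inverse Gram matrix included, we get
\[
\mathcal{D}=\sum|w_j|^2+\mathcal{Q}+O(F\beta^2),\qquad
\mathcal{Q}=\sum_j|B_j|^2-2\sum_{j,k}|B_jw_k|^2 .
\]
The first sum is the Ricci term.

The tensor $\langle B_jw_k,w_l\rangle$ is symmetric in $j,k$ and skew in $k,l$, so it vanishes. Let $\hat w_k$ be the unit vectors along the nonzero $w_k$. Let $B_j^\perp$ be the compression of $B_j$ to their orthogonal complement. Then $|B_j|^2=|B_j^\perp|^2+2\sum_k|B_j\hat w_k|^2$, and therefore
\[
\mathcal{Q}=\sum_j|B_j^\perp|^2+2\sum_{j,k}\beta_k^2|B_j\hat w_k|^2 .
\]
Take $j$ with $\beta_j=\beta$. Either $|B_j^\perp|\geq\beta/(C\kappa)$, or $|B_j\hat w_k|\geq\beta/(C\kappa)$ for some $k$. In the second case $|w_k||B_j\hat w_k|=|B_kw_j|\leq\beta_k/\kappa$. Together with $|w_k|^2+\beta_k^2=1$, this gives $\beta_k\geq\beta/C$. In both cases $\mathcal{Q}\geq\beta^4/(C\kappa^2)$. Hence
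\[
\mathcal{D}\geq1+\frac{\beta^4}{C\kappa^2}-CF\beta^2\geq1-C\kappa^2F^2 .\quad\fbox{}
\]

\noindent{\em Proof of Proposition \ref{boch}}. Let $\zeta=\max(0,1-d(\cdot,S_i))$. Fix $r\in(0,1)$ and put $p^a=\Phi^{re_a}p$. Let $\mathcal{Z}(p)$ be the law of $Z(p,A)$, for $A$ uniform in $\BB_1$. It belongs to the compact space of probability measures on the closed subsets of $\fe$.

Push forward $\PP$, restricted to the frames above $N_2S_i$, by the variables
\[
\zeta(p),\quad\zeta(p^a),\quad\mathcal{Z}(p),\quad\mathcal{Z}(p^a),\quad\Rm_p,\quad\Pi(p,re_a),\quad E(p,re_a)\qquad(1\leq a\leq d).
\]
These measures are tight, and we take a weak limit. By Lemma \ref{lattice}, almost everywhere in the limit the $\mathcal{Z}$'s are Dirac masses at nonzero discrete groups. Call their spans $\fg$ and $\fg^a$. Then $c(\fg,\fg)=0$, and $\fg^a=\Pi^a\fg$ by Lemma \ref{transport}.

Since $\Phi^{re_a}$ preserves $\PP$, we have $\int\zeta^aH_a(\fg^a)=\int\zeta H_a(\fg)$. Also $\int|\zeta^a-\zeta|\leq r\alpha$. Thus
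\[
\int\zeta\sum_a\bigl(H_a(\Pi^a\fg)-H_a(\fg)\bigr)\leq Cr\alpha/\kappa .
\]
By (\ref{exp}), the sum equals $r\mathcal{D}(\fg)+O_\kappa(r^2(F^2+\sum_aE^a))$. Where $r^2E^a>1$, this follows instead from the boundedness of $H_a$. Lemma \ref{div} now gives
\[
\limsup\PP(S_i)\leq C\kappa^2\Lambda+C\alpha/\kappa+C_\kappa\Lambda r .
\]
Let $r\to0$. \fbox{}

\subsection{Charts carrying the canonical measure}\label{chartsec}

\begin{corollary}\label{charts}
For every $t>0$ there is $C_t=C(n,\ell,t)$ with the following property. Every $\ell$-admissible $X$ has a collection of at most $C_tV$ holomorphic embeddings $\iota:\BB_4\to U$ such that
\[
C_t^{-1}\omega_0\leq\iota^*\omega\leq C_t\omega_0,\qquad\mu(\iota(\BB_1))\geq C_t^{-1},
\]
and the sets $\iota(\BB_1)$ cover $U$ up to $\mu$-measure $tV$. \fbox{}
\end{corollary}
{\em Proof}. We first show that $\nu\{v<\delta\}/\nu(U)\to0$ as $\delta\to0$, uniformly in $X$. Otherwise there are $U_i$ with $\PP\{v<1/i\}\geq\varepsilon>0$. Choose $C_0$ such that $v(x)\leq C_0v(y)$ whenever $d(x,y)\leq1$. By the pigeonhole principle, there are $\delta_i\geq1/i$ with $\delta_i\to0$ and $\PP\{\delta_i\leq v\leq C_0\delta_i\}\to0$.

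Let $\Omega_i$ be given by Proposition \ref{curv}, and put $S_i=\{v<\delta_i\}\setminus N_6\Omega_i$. For large $i$, Proposition \ref{boch} applies with $\Lambda=CQ$ and $\alpha=C/Q$. Taking $\kappa=Q^{-2/3}$, we get $\varepsilon\leq CQ^{-1/3}$. This is false for large $Q$.

In a unit ball of volume at least $\delta$ in an Einstein manifold, the points whose harmonic radius or curvature scale is less than $r$ have volume at most $C_\delta r$ (\cite{c-n}). So, outside a set of arbitrarily small relative volume, $U$ has bounded geometry at a definite scale. It therefore has holomorphic charts of definite size there. Center the charts at the points of a maximal separated set, and recall that $\mu\leq C\nu$ and $\nu(U)\leq CV$. Finally, discard the charts of very small $\mu$-measure. \fbox{}

\section{Dynamical systems of Bergman kernels}

\subsection{Stability of the fixed point}

Let $\psi\geq\phi-O(1)$ be locally bounded on $U$. Then $H^0(X,mK_X)\subset\mathcal{H}_m(\psi)$. With an orthonormal basis $\{s_j\}$ of this {\em subspace}, define the probability measure
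\[
\beta_m(\psi)=P_m^{-1}\sum|s_j|^2e^{-(m-1)\psi}\tau .
\]
It is unchanged when a constant is added to $\psi$. If $\mu_m=e^{\psi_m}\tau$, then (\ref{bal}) says that $\beta_m(\psi_m)=\mu_m$.

\begin{lemma}\label{stab}
$\|\mu_m-e^\psi\tau\|\leq3\,\|\beta_m(\psi)-e^\psi\tau\|$. \fbox{}
\end{lemma}
{\em Proof}. Let $W=\{\psi_m<\psi\}$. Berndtsson's comparison principle (\cite{b}) gives $\beta_m(\psi)(W)\leq\beta_m(\psi_m)(W)$. We recall the reason. If $G_1,G_2$ are the Gram matrices over $W$ and over its complement, then $P_m\beta_m(W)=\tr((G_1+G_2)^{-1}G_1)$. This increases with $G_1$ and decreases with $G_2$. Hence
\[
\int(e^\psi\tau-\mu_m)_+\leq\int_W(e^\psi\tau-\beta_m(\psi)).
\]
Since $\mu_m$ and $\beta_m(\psi)$ have the same mass, the lemma follows. \fbox{}

\subsection{Bergman kernels in a chart}

Fix a small $t>0$ and a chart as in Corollary \ref{charts}. There $\ddb\rho$ is bounded, so on $\BB_3$ the function $\rho$ differs from a pluriharmonic function by a uniformly bounded one. We subtract this pluriharmonic function from all weights and add it to $\log\tau$. This is only a change of local frame.

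Write $\tau=\tau_0\,dz$. Now $\rho$ and $\log\tau_0$ are bounded and have bounded Laplacian. The function $\phi$ is plurisubharmonic and bounded above, and $\int_{\BB_1}e^\phi\tau\geq C_t^{-1}$. So the triples $(\phi,\rho,\tau_0)$, for all $X$ and all charts, have compact closure $\mathcal{C}$ in $L^1(\BB_2)\times C^0(\overline{\BB}_2)^2$. Every triple in $\mathcal{C}$ satisfies
\begin{equation}\label{sub}
\ddb\rho\geq C_t^{-1}\omega_0,\qquad\det(\phi_{j\bar k})_{ac}\geq e^\phi\tau_0\quad\mbox{a.e.},
\end{equation}
where $ac$ denotes the absolutely continuous part. Indeed the second condition is equivalent to the inequalities $\sum a^{j\bar k}\phi_{j\bar k}\geq n(e^\phi\tau_0)^{1/n}$ for all constant positive matrices $a$ with $\det a=1$, and these pass to limits.

\begin{lemma}\label{fock}
For all $b>1$ and $\epsilon>0$, there are $R$, $m_0$ and a weakly open neighbourhood $\mathcal{N}$ of the zero current on $\BB_R$ with the following property, for all $X$ and all charts. Let $\psi$ be plurisubharmonic and locally bounded on $U$. Let $x\in\BB_1$ and $m\geq m_0$, and put $\varphi(z)=(m-1)\psi(x+z/\sqrt m)$. Suppose that on $\BB_R$
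\begin{equation}\label{hyp}
\ddb\varphi\geq b^{-1}\omega_0,\qquad\ddb(\varphi-\mathsf{q})\in\mathcal{N},
\end{equation}
where $\mathsf{q}(z)$ is a hermitian form with eigenvalues in $(b^{-1},b)$. Then there is a pluriharmonic $h$ with $\|\varphi-h-\mathsf{q}\|_{L^1(\BB_2)}\leq\epsilon$, $\varphi(0)\leq h(0)+\epsilon$, and
\[
\Bigl\|\log\frac{\tau_0(x)\,K_m(\psi)(x+z/\sqrt m)}{(m/2\pi)^n\det\mathsf{q}}-h-\mathsf{q}\Bigr\|_{C^3(\BB_1)}\leq\epsilon .\quad\fbox{}
\]
\end{lemma}
{\em Proof}. Take a sequence with $R,m\to\infty$, with $\mathsf{q}$ convergent, and with $\ddb(\varphi-\mathsf{q})\to0$ weakly. For suitable pluriharmonic $h$, we have $\varphi-h\to\mathsf{q}$ in $L^1_{loc}(\mathbb{C}^n)$. We absorb $h$ in the frame. By Hartogs' lemma, $\varphi\leq\mathsf{q}+o(1)$ locally uniformly. By Skoda's uniform integrability theorem, $e^{-\varphi}\to e^{-\mathsf{q}}$ in $L^1_{loc}$.

After rescaling, sections of norm one are locally bounded. Their limits have norm at most one in the Fock space of $e^{-\mathsf{q}}dz$.

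Conversely, cut off a polynomial $u$ between the radii $R'$ and $2R'$. Regard it as an $n$-form with values in a line bundle of curvature $(m-1)\ddb\psi+\eta\geq0$ on the Stein manifold $U$. The $L^2$ estimate for $\bar\partial$ (\cite{de}) corrects it to an element of $\mathcal{H}_m(\psi)$. The squared norm of the correction is at most $Cb\int_{R'<|z|<2R'}|u|^2e^{-\mathsf{q}}dz+o(1)$, which is small for large $R'$.

Thus the rescaled kernels converge pointwise to the Fock kernel $(2\pi)^{-n}\det\mathsf{q}\;e^{\mathsf{q}}$. They are locally bounded sums of squares of holomorphic functions, so they converge smoothly. \fbox{}

\subsection{Proof of Theorem \ref{general}}

Let $X_i$ be $\ell$-admissible and let $m_i\to\infty$. It suffices to show that, for each small $t$, a subsequence satisfies $\|\mu_{m_i}-\mu/V\|\leq Ct$. We drop the index $i$ from the objects on $X_i$.
\vspace{1mm}

\noindent{\em Step 1. One good level.} Put $\psi=(1-t)\phi+t\rho$. By Proposition \ref{dom} and H\"older's inequality,
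\[
\psi\geq\phi-Ct,\qquad\int_Ue^\psi\tau\leq C^tV,
\]
and $\psi\leq(1+\ell t)\phi+O(1)$ near the general points of $D$.

Take the counting measure of the triples of $X_i$, divided by $V$. Along a subsequence these measures converge to a finite measure $\Xi$ on $\mathcal{C}$. Given $b$ and a multiple $k$ of $\ell$, let $\bar\phi(x)$ be the mean of $\phi$ over the ball of radius $k^{-1/2}$ about $x$. Call $x\in\BB_1$ {\em regular} for a triple if the second condition of (\ref{hyp}) holds at level $k$, with $\epsilon=t/b$ and with some $\mathsf{q}$ such that
\[
\det\mathsf{q}>(1-t)^{n+1}e^{\bar\phi(x)}\tau_0(x).
\]
This is an open condition on $\mathcal{C}\times\BB_1$. The first condition of (\ref{hyp}) is automatic if $b\geq2C_t/t$.

Fix a triple. At almost every $x$, the rescalings of $\ddb\psi$ converge to its density at $x$, and $\bar\phi(x)\to\phi(x)$. By (\ref{sub}), such an $x$ is regular when $b$ is large and $k$ is then large. So we may fix $b$ and an arbitrarily large $k$ for which the closed set of irregular pairs has $\Xi\otimes dz$-measure as small as we like. The density of $\mu$ is bounded in the charts. Hence, for large $i$, the set $U'\subset U$ of points regular in some chart satisfies
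\[
\mu(U')\geq(1-2t)V.
\]

\noindent{\em Step 2. A smooth approximate solution.} Put $\psi'=k^{-1}\log K_k(\psi)$. Let $x\in U'$. We apply Lemma \ref{fock}, together with $\bar\phi(x)\geq\phi(x)$. If $k$ was chosen large enough, then
\begin{equation}\label{low}
\psi'(x)\geq\phi(x)-Ct,\qquad\det(\psi'_{j\bar l})(x)\geq(1-Ct)e^{\phi(x)}\tau_0(x).
\end{equation}
Moreover, on the ball of radius $k^{-1/2}$ about $x$, the complex Hessian of $\psi'$ is positive, bounded and Lipschitz, uniformly in $x$ and $i$.

By Lemma \ref{count}, $\dim\mathcal{H}_k(\psi)\leq Ck^nV$ and $\psi'\leq(1+2\ell t)\phi+O(1)$. H\"older's inequality, used as in \cite{t1}, gives
\[
\int_Ue^{\psi'}\tau\leq\bigl(\dim\mathcal{H}_k(\psi)\bigr)^{1/k}\Bigl(\int_Ue^\psi\tau\Bigr)^{1-1/k}\leq(1+Ct)V .
\]
Set $\Psi=\max(\psi',\phi-T)$. We take $T=T(X_i)$ so large that $e^{-T}\leq t$ and $\Psi=\psi'$ on all the balls above. By (\ref{low}) and the bound on the mass,
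\begin{equation}\label{one}
\|e^\Psi\tau-\mu\|\leq CtV .
\end{equation}

\noindent{\em Step 3. All large levels.} By the Lipschitz bound, Lemma \ref{fock} applies to $\Psi$ at every $x\in U'$ and at every level $m\geq m_1$, where $m_1$ is independent of $i$. By (\ref{low}), the measure
\[
\hat\beta_m=(2\pi/m)^nK_m(\Psi)e^{-(m-1)\Psi}\tau
\]
is at least $(1-Ct)\mu$ on $U'$. Its mass is $(2\pi/m)^n\dim\mathcal{H}_m(\Psi)$, which is at most $(1+Ct)V$ by Lemma \ref{count}. Hence
\[
\|\hat\beta_m-\mu\|\leq CtV\qquad(m\geq m_1).
\]

Now take $m=m_i$. Let $m^-\equiv m$ mod $\ell$ be maximal with $(1+2\ell t)m^-+\ell\leq m$. For large $i$ the last estimate holds at level $m^-$. So Lemma \ref{count}(2) gives
\[
P_m\geq\dim\mathcal{H}_{m^-}(\Psi)\geq(1-Ct)(m/2\pi)^nV .
\]
The measure $(2\pi/m)^nP_m\beta_m(\Psi)$ comes from a subspace of $\mathcal{H}_m(\Psi)$, so it is at most $\hat\beta_m$. The two masses differ by at most $CtV$. Therefore
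\begin{equation}\label{two}
\|\beta_m(\Psi)-\mu/V\|\leq Ct .
\end{equation}
Apply Lemma \ref{stab} to $\Psi-\log V$. By (\ref{one}) and (\ref{two}), $\|\mu_m-\mu/V\|\leq Ct$. This proves Theorem \ref{general}, and hence Theorem \ref{main}. \fbox{}

\section{Relative version of Theorem \ref{general}}

The relative canonical measure of \cite[Theorem 4.1]{t1} has plurisubharmonic local weights. It is shown there to restrict to the canonical measure of the fiber outside a null set of the base. Uniform convergence removes this exception over the smooth locus.

\begin{theorem}\label{relative}
Let $\pi:\mathcal{X}\to S$ be a smooth projective family whose fibers are connected and have nonnegative Kodaira dimension.
\begin{enumerate}
\item[(1)] Suppose that the family is algebraic, with $S$ not necessarily complete. Then there is $\ell$ such that $\mu_m(X_s)\to V^{-1}\mu_{can}(X_s)$ in total variation, uniformly on all of $S$, as $m\to\infty$ through multiples of $\ell$.
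\item[(2)] Suppose that $S$ is a complex manifold. Then $s\mapsto\mu_{can}(X_s)$ is continuous in total variation, in any local $C^\infty$ trivialization. The relative canonical measure restricts to $\mu_{can}(X_s)$ for every $s\in S$. \fbox{}
\end{enumerate}
\end{theorem}
{\em Proof}. (1) An $\ell$-admissible variety is $k\ell$-admissible for all $k\geq1$. So, by Theorem \ref{general} and noetherian induction, it suffices to find $\ell$ on a nonempty Zariski open subset of an irreducible $S$.

On the generic fiber, choose $s_0,\dots,s_n$ with algebraically independent ratios. Resolve the cyclic cover defined by a root of $s_0$. Over a dense open subset $U_0$ of $Y$, an eigenspace of its primitive middle cohomology along the Iitaka fibers is a variation as in Definition \ref{adm}(3) (cf.\ \cite[Section 2.2]{t1}). Shrink $U_0$ so that Definition \ref{adm}(1) holds on it. Choose $\sigma$ vanishing on $Y\setminus U_0$, and replace it by a power to obtain Definition \ref{adm}(2). Multiply the $s_j$ by a power of $s_0$ to make the levels equal. These data spread out over a Zariski open subset of $S$.

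(2) Locally the family is induced from an open subset of a Hilbert scheme, so (1) applies. By invariance of plurigenera (\cite{siu}), $V$ is locally constant and the spaces $H^0(X_s,mK_{X_s})$ form a vector bundle. The contraction $T$ of Section \ref{dyn} depends continuously on $s$, and so does its fixed point. Thus $\mu_{can}(X_s)$ is a locally uniform limit of continuous families of measures.

In local product coordinates, write $\mu_{can}(X_s)=e^{u_s}dz$. By compactness of plurisubharmonic functions, $s\mapsto u_s$ is continuous in $L^1_{loc}$. Let $u(s,z)$ be the plurisubharmonic weight of the relative canonical measure, so that $u(s,\cdot)=u_s$ for almost every $s$. Mollify $u(s,z)$ and $u_s(z)$ in the variable $z$. We obtain a plurisubharmonic function and a continuous function of $(s,z)$ which agree almost everywhere, and therefore everywhere. Letting the radius of the mollifier tend to zero gives $u(s,\cdot)=u_s$ for every $s$. \fbox{}

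\end{document}
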